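\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\del{\partial}
\newcommand\eps{\epsilon}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\Hcal{\mathcal H}
\newcommand\Gcal{\mathcal G}
\newcommand\Jcal{\mathcal J}
\newcommand\Scal{\mathcal S}
\newcommand\Tcal{\mathcal T}
\newcommand\bA{\mathbf A}
\newcommand\bB{\mathbf B}
\newcommand\bE{\mathbf E}
\newcommand\bV{\mathbf V}
\newcommand\tE{\widetilde E}
\DeclareMathOperator\dive{div}
\DeclareMathOperator\curl{curl}
\DeclareMathOperator\Rea{Re}
\DeclareMathOperator\Ima{Im}

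\begin{document}

\title{Global evolution of the Maxwell--Dirac system near the nonrelativistic limit:
large data and convergence uniform in time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using a hyperboloidal foliation adapted to the speed of light $c$, we justify the nonrelativistic limit of the three-dimensional Maxwell--Dirac system on the whole half-line $t\ge0$. The data are smooth, of arbitrary size, and purely Coulombic outside a ball. If the corresponding Schr\"odinger--Poisson solution disperses, then for all large $c$ the Maxwell--Dirac solution is global, decays at the sharp interior rate uniformly in $c$, and exhibits modified scattering. The charge density and the scattering state converge at the rate $c^{-1+\eta}$ for every $\eta>0$, the former uniformly in time. The dispersion hypothesis is necessary for these conclusions, and we verify it for small spinors and for spinors of arbitrarily large charge. The proof rests on the hyperboloidal Dirac energy of Dong, LeFloch and Wyatt, which does not involve the mass.
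\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\paragraph*{Objective.}

As the speed of light $c$ tends to infinity, solutions of the Maxwell--Dirac system approach solutions of a Schr\"odinger--Poisson system. This is known on bounded time intervals \cite{BMS,MN}. Our aim is to construct the solutions for all time and to prove that the limits $c\to\infty$ and $t\to\infty$ commute.

The starting point is an observation of Dong, LeFloch and Wyatt \cite{DLW}: the first-order Dirac equation has a positive energy on hyperboloids in which the mass does not appear. They used it to let the fermion mass tend to zero in a Higgs model, where the gauge field is massive. We use it for a rest energy $c^2$ tending to infinity, and for a massless gauge field with its long-range interaction.

\paragraph*{The Maxwell--Dirac model.}

Set $\eps:=1/c$. Let $\beta=\gamma^0=\mathrm{diag}(I_2,-I_2)$ and $\alpha^j=\gamma^0\gamma^j$ be the Dirac matrices. They are Hermitian, square to $I_4$, and anticommute pairwise. The unknowns are a spinor $\psi:\RR^{1+3}\to\CC^4$ and real potentials $\bV,\bA$, subject to
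\begin{equation}\label{eq:MD}
\begin{aligned}
&i\del_t\psi=c\,\alpha\cdot(-i\nabla-\eps\bA)\psi+c^2\beta\psi+\bV\psi,\\
&\eps\del_t\bE=\curl\bB-\psi^*\alpha\psi,\qquad \dive\bE=|\psi|^2,\\
&\bE=-\nabla\bV-\eps\del_t\bA,\qquad \bB=\curl\bA.
\end{aligned}
\end{equation}
Smooth data $(\psi,\bA,\bE)|_{t=0}=(\psi_0,\bA_0,\bE_0)$, independent of $c$, are called \textbf{admissible} if $\dive\bE_0=|\psi_0|^2$ and, for some $R>0$,
\begin{equation}\label{eq:data}
\psi_0=0,\qquad \bA_0=0,\qquad \bE_0=\frac{Q\,x}{4\pi|x|^3}\qquad\text{for }|x|\ge R,
\end{equation}
where $Q=\int|\psi_0|^2dx$. Every $\psi_0\in C_c^\infty$ belongs to an admissible data set, because a test function with zero integral is the divergence of a test vector field.

\paragraph*{The limit model: the Schr\"odinger--Poisson equations.}

Formally $\psi\approx e^{-ic^2t\beta}u$, where $u:[0,\infty)\times\RR^3\to\CC^4$ solves
\begin{equation}\label{eq:SP}
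i\del_tu=-\frac\beta2\Delta u+\Big(\frac1{4\pi|x|}*|u|^2\Big)u,\qquad u(0)=\psi_0 .
\end{equation}
We call $\psi_0$ \textbf{dispersive} if \eqref{eq:SP} has a global solution, continuous in time with values in the Schwartz class $\Scal$, such that
\begin{equation}\label{eq:H}
\sup_{t\ge0}\,(1+t)^{4/3}\|u(t)\|_{L^\infty}<\infty .
\end{equation}
This asks for less than the linear decay rate $t^{-3/2}$, and involves no smallness.

\paragraph*{The global nonrelativistic limit.}

\begin{theorem}[Global existence and convergence uniform in time]\label{thm:main}
Let $(\psi_0,\bA_0,\bE_0)$ be admissible data with $\psi_0$ dispersive. There exists $c_0$ such that, for every $c\ge c_0$, the system \eqref{eq:MD} has a smooth solution on $[0,\infty)\times\RR^3$, unique up to gauge. With constants independent of $c$, it satisfies
\begin{equation}\label{eq:decay}
|\psi|\le C(1+t)^{-3/2},\qquad |\bE|+|\bB|\le C(1+t)^{-2}\qquad\text{for }|x|\le \tfrac c2(1+t),
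\end{equation}
and, for every $\eta>0$,
\begin{equation}\label{eq:flat}
\sup_{t\ge0}\big\||\psi(t)|^2-|u(t)|^2\big\|_{L^1(\RR^3)}\le C_\eta\,c^{-1+\eta}.
\end{equation}
Moreover, $\psi$ and $u$ exhibit modified scattering, and their scattering states differ by $O(c^{-1}(\log c)^m)$ for some $m$, in the sense of Theorem~\ref{thm:full}.
\end{theorem}

\begin{corollary}[Small spinors and spinors of large charge]\label{cor:examples}
For every $\varphi\in C_c^\infty(\RR^3;\CC^4)$ there is $\kappa>0$ such that Theorem~\ref{thm:main} applies to all admissible data with
\[
\psi_0=\mu\,e^{i\lambda\beta|x|^2/2}\varphi,\qquad \lambda\ge1,\quad \mu^2\le\kappa\lambda .
\]
\end{corollary}

The choice $\lambda=1$ covers the small multiples of any given spinor. The choice $\mu=1$ with $\lambda$ large covers spinors with any prescribed density $|\varphi|^2$. In both cases the electromagnetic data may be large, and both the upper and the lower half of the spinor may be of order one.

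\begin{remark}
The hypothesis \eqref{eq:H} is necessary: letting $c\to\infty$ in \eqref{eq:decay} and \eqref{eq:flat} gives $|u|\le C(1+t)^{-3/2}$. Some restriction is to be expected, since \eqref{eq:SP} is focusing for the lower half of $u$, and \eqref{eq:MD} has solitary waves near those of \eqref{eq:SP}; see \cite{CS}. We do not know whether every large $\psi_0$ with vanishing lower half is dispersive. That question concerns \eqref{eq:SP} alone.
\end{remark}

\paragraph*{Earlier results and strategy of proof.}

Bechouche, Mauser and Selberg \cite{BMS} showed that, for bounded $H^1$ data, the lifespan of \eqref{eq:MD} grows at least like $\log c$, and they proved convergence on bounded time intervals. Masmoudi and Nakanishi \cite{MN} also justified the limit on bounded intervals. These works allow much rougher data than ours. Nonrelativistic limits valid for all time are known for short-range nonlinearities, for instance for nonlinear Klein--Gordon equations \cite{Nak} and for the cubic Dirac equation \cite{CH}. To our knowledge there has been no such result for \eqref{eq:MD}.

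For fixed $c$, small localized data yield global solutions \cite{Geo,FST}. Their modified scattering is established in \cite{FST,HIS,CL}, and the failure of linear scattering is studied in \cite{CL2}. These theorems do not reach our regime. Indeed, the substitution $(t,x,\psi)\to(c^2t,cx,c^{-2}\psi)$, which normalizes the speed of light, produces a spinor whose weighted norm $\||x|\psi_0\|_{L^2}$ is of order $c^{1/2}$. For the scalar version of \eqref{eq:SP}, small-data modified scattering is proved in \cite{HN,KP}.

We use the hyperboloidal method \cite{Kla,LM} with the leaves $c^2(1+t)^2-|x|^2=c^2s^2$. After division by $s$, each leaf is a hyperbolic space of curvature $-c^{-2}$, on which we take covariant Sobolev norms, as is done near the Milne model \cite{AM,BF}. As $c\to\infty$ the leaves flatten, and our variables become the lens transform of \eqref{eq:SP}.

\paragraph*{Difficulties of the global problem.}

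First, the Dirac operator has coefficients of size $c$ and $c^2$. The energy of \cite{DLW} sees neither. Commuting with covariant derivatives costs only $c$ times the curvature, which is $O(1/c)$.

Second, the energy estimate for Maxwell's equations has the source $c\,\psi^*\alpha\psi$, which is of size $c$ and is not integrable in time. We remove it by adding a quadratic expression in $\psi$ to the electric field. This follows Tsutsumi's change of unknown \cite{Tsu}, as used in \cite{DLW}. The algebra behind it is Gordon's decomposition of the current \cite{Gor}.

Third, on flat slices even the free Dirac flow does not converge uniformly in time, since its phase differs from the Schr\"odinger phase by about $t|\xi|^4/c^2$. The factor $e^{-ic^2s\beta}$, with $s$ the hyperboloidal time, absorbs this difference.

Finally, the potentials decay at the critical rate $1/s$ and are not small, so a direct Gronwall argument loses a large power of $s$. We estimate the potentials through their own evolution equations, whose sources carry a factor $s^{-2}$. Both the energy estimates and the error estimates then become triangular and lose only powers of $\log s$.

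\paragraph*{Organization.}

Section~\ref{sec:energy} sets up the foliation and the energy estimates. Section~\ref{sec:SP} treats the limit model. In Section~\ref{sec:gauge} we fix the gauge and move the data to the first hyperboloid. Section~\ref{sec:structure} contains the two changes of unknown, and Section~\ref{sec:boot} the bootstrap argument.

\section{Hyperboloidal energy estimates uniform in the speed of light}\label{sec:energy}

\subsection{The foliation}

Write $\la z\ra=(1+|z|^2)^{1/2}$ and introduce
\[
s:=\big((1+t)^2-\eps^2|x|^2\big)^{1/2},\qquad y:=x/s,\qquad \ell=\ell(s):=1+\log s .
\]
The level sets of $s$ are denoted by $\Hcal_s$. We have $1+t=s\la\eps y\ra$ and
\[
-c^2dt^2+|dx|^2=-c^2ds^2+s^2h,\qquad h:=|dy|^2-\frac{\eps^2(y\cdot dy)^2}{\la\eps y\ra^2}.
\]
The manifold $\Sigma_\eps=(\RR^3,h)$ is the hyperbolic space of curvature $-\eps^2$, with volume element $dy/\la\eps y\ra$, and $\Sigma_0$ is Euclidean space. Unless stated otherwise, $\nabla$, $\dive$, $\curl$ and all norms refer to $\Sigma_\eps$, and $\|\cdot\|$ is the $L^2$ norm. Vector fields are identified with one-forms. We write $H^\infty=\bigcap_kH^k$.

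Implicit constants may depend on the data and on the number of derivatives, but never on $c$ or on the length of a time interval. The same holds for the exponent $m$, which may change from line to line.

\subsection{Sobolev-type and elliptic estimates}

Let $\Gcal$ be the Green operator of the nonnegative Laplacian on $\Sigma_\eps$, and let $\PP:=1+\nabla\Gcal\dive$ be the orthogonal projection onto divergence-free fields.

\begin{lemma}\label{lem:sob}
The following estimates hold uniformly in $\eps\in[0,1]$:
\begin{align}
&\|f\|_{L^6}\lesssim\|\nabla f\|,\qquad \|f\|_{L^\infty}\lesssim\|\nabla f\|_{H^1},\qquad
\|f\|_{H^2}\lesssim\|f\|^{1-2/k}\|f\|_{H^k}^{2/k}\quad(k\ge2),\label{eq:sob}\\
&\|fg\|_{H^l}\lesssim\|f\|_{H^k}\|g\|_{H^l}\qquad(k\ge2,\ 0\le l\le k),\label{eq:prod}\\
&\|[\nabla^l,f]g\|\lesssim\|\nabla f\|_{H^{k-1}}\|g\|_{H^{l-1}}\qquad(k\ge3,\ 1\le l\le k),\label{eq:comm}\\
&\|\Gcal f\|_{L^6}\lesssim\|f\|_{L^{6/5}},\qquad\|\Gcal\dive X\|_{L^6}\lesssim\|X\|,\qquad\|\PP X\|_{H^k}\lesssim\|X\|_{H^k},\label{eq:green}\\
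&\|\nabla A\|_{H^k}\lesssim\|\curl A\|_{H^k}+\eps\|A\|\qquad\text{if }\dive A=0.\label{eq:divcurl}
\end{align}
Here $f$ and $g$ may be tensors or spinors, except in \eqref{eq:green}, and in \eqref{eq:sob} we assume $f\in L^6$. Furthermore, if $\del_sX=(c/s)\curl Y+f_1$ and $\del_sY=-(c/s)\curl X+f_2$, then
\begin{equation}\label{eq:maxen}
\|(X,Y)(s)\|_{H^k}\lesssim\|(X,Y)(1)\|_{H^k}+\int_1^s\|(f_1,f_2)\|_{H^k}\,d\sigma .
\end{equation}
\end{lemma}

\begin{proof}
The first inequality holds on $\Sigma_1$ and on $\Sigma_0$ and is scale invariant; Kato's inequality extends it to sections of bundles. The $\Sigma_\eps$ have uniformly bounded geometry, so the usual embedding, interpolation and product estimates hold uniformly \cite{Heb}. This gives \eqref{eq:sob} and \eqref{eq:prod}. The estimate \eqref{eq:comm} follows from the Leibniz rule and the product estimates, since each term has a derivative on $f$. The bounds on $\Gcal$ follow from the first inequality and its dual.

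The curvature is parallel and of size $\eps^2$. Hence, by integration by parts, the $H^k$ norm of a one-form is uniformly equivalent to $\|(1+\Delta_H)^{k/2}\cdot\|$, where $\Delta_H\ge0$ is the Hodge Laplacian. Both $\PP$ and the symmetric operator $\curl$ commute with $\Delta_H$. This proves the bound on $\PP$, as well as \eqref{eq:maxen}.

Finally, Bochner's identity gives $\|\nabla q\|\lesssim\|\curl q\|+\|\dive q\|+\eps\|q\|$ for tensor-valued one-forms $q$. We apply it to $q=\nabla^lA$ for $l=0,\dots,k$. The commutators are $O(\eps^2|\nabla^{l-1}A|)$, and \eqref{eq:divcurl} follows by induction.
\end{proof}

We shall also use the following consequence of \eqref{eq:sob} and \eqref{eq:comm}:
\begin{equation}\label{eq:prodA}
\|Ag\|_{H^l}\lesssim\|\nabla A\|_{H^{k-1}}\|g\|_{H^l}\qquad(k\ge3,\ l\le k).
\end{equation}

\subsection{The Dirac energy on hyperboloids}

Boosting the Cartesian frame gives the orthonormal frame $(\eps\del_s,s^{-1}e_j)$. The vectors $e_j$ and the lift $\Lambda$ of the boost to spinors are
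\[
e_j=\del_{y^j}+\frac{\eps^2y^jy^k}{1+\la\eps y\ra}\,\del_{y^k},\qquad
\Lambda=\frac{1+\la\eps y\ra-\eps\,\alpha\cdot y}{\sqrt{2+2\la\eps y\ra}} .
\]
One computes $\Lambda^2=\la\eps y\ra-\eps\alpha\cdot y$, $\Lambda\beta\Lambda=\beta$, and
\begin{equation}\label{eq:conn}
\Lambda\,e_j(\Lambda^{-1})=\omega_j+\frac\eps2\alpha^j,\qquad
\omega_j:=-\frac{\eps^2[\alpha\cdot y,\alpha^j]}{4(1+\la\eps y\ra)} .
\end{equation}
Here $\nabla_j=e_j+\omega_j$ is the spin connection of $\Sigma_\eps$, for which $\alpha$ and $\beta$ are parallel. Define
\[
\Psi:=s^{3/2}\Lambda\psi .
\]
Then $(\eps\del_t+\alpha\cdot\nabla_x+ic\beta)\psi=s^{-3/2}\Lambda(\eps\del_s+s^{-1}\alpha\cdot\nabla+ic\beta)\Psi$, and
\[
\|\Psi(s)\|^2=\int_{\Hcal_s}\Big(\psi^*\psi-\frac{x_j}{c(1+t)}\,\psi^*\gamma^0\gamma^j\psi\Big)dx .
\]
The right-hand side is the energy functional of \cite{DLW}.

Write the potential one-form as $\bA\cdot dx-c\bV dt=A-c\,s^{-1}V\,ds$, where $A(s)$ is a one-form on $\Sigma_\eps$. The Dirac equation becomes
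\begin{equation}\label{eq:dirac}
i\del_s\Psi=c^2\beta\Psi+\frac cs\,\alpha\cdot\pi\Psi+\frac Vs\Psi,\qquad \pi:=-i\nabla-\eps A .
\end{equation}

\begin{proposition}[Energy estimate uniform in $c$]\label{prop:dirac}
For $H^\infty$ solutions of \eqref{eq:dirac}, the norm $\|\Psi(s)\|$ is constant. For $k\ge3$ and $1\le l\le k$,
\[
\|\Psi(s)\|_{H^l}\lesssim\|\Psi(1)\|_{H^l}+\int_1^s\big(\eps+\|\nabla V\|_{H^{k-1}}+\|\nabla A\|_{H^{k-1}}\big)\|\Psi\|_{H^{l-1}}\frac{d\sigma}\sigma .
\]
\end{proposition}

\begin{proof}
The operator on the right of \eqref{eq:dirac} is symmetric, also on tensor-valued spinors, so only its commutators with covariant derivatives contribute. The term $c^2\beta$ commutes with $\nabla^l$. Since the curvature is parallel, $c\,|[\nabla^l,\alpha\cdot\nabla]\Psi|\lesssim c\,\eps^2|\nabla^{l-1}\Psi|$. The remaining commutator $[\nabla^l,V-\alpha\cdot A]\Psi$ is bounded by \eqref{eq:comm}.
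\end{proof}

The next lemma replaces a smallness assumption.

\begin{lemma}[Triangular Gronwall inequality]\label{lem:gron}
Let $k\ge3$ and $0<\delta<1/2$. Let $X_0,\dots,X_k\ge0$ and $F\ge1$ be continuous on $[1,s_*]$, with $F$ nondecreasing. Suppose that $X_0\lesssim1$, $X_{k-1}\lesssim s^\delta$, and, for $1\le l\le k$,
\[
X_l(s)\lesssim1+\int_1^s\ell FX_{l-1}\frac{d\sigma}\sigma,\qquad
F(s)\lesssim1+\int_1^s\big(X_{k-1}X_k+\ell FX_{k-1}^2\big)\frac{d\sigma}{\sigma^2}.
\]
Then $F\lesssim1$ and $X_l\lesssim\ell^{2l}$ for $l\le k$.
\end{lemma}

\begin{proof}
The first inequality with $l=k$ gives $X_k\lesssim s^\delta\ell F$. The second then reads $F\lesssim1+\int_1^s\sigma^{2\delta-2}\ell F\,d\sigma$. The weight is integrable, so $F\lesssim1$. The bounds on $X_l$ follow by induction on $l$.
\end{proof}

\section{Dispersive solutions of the Schr\"odinger--Poisson model}\label{sec:SP}

\subsection{Estimates for the profile}

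In this subsection all norms and derivatives are Euclidean. The lens transform
\[
u(t,x)=(1+t)^{-3/2}e^{i\beta|x|^2/(2(1+t))}\,\Phi^\infty\Big(1+t,\frac x{1+t}\Big)
\]
turns \eqref{eq:SP} into
\begin{equation}\label{eq:lens}
i\del_s\Phi^\infty=-\frac\beta{2s^2}\Delta\Phi^\infty+\frac{V^\infty}s\Phi^\infty,\qquad
V^\infty=\frac1{4\pi|y|}*|\Phi^\infty|^2,
\end{equation}
with $\Phi^\infty(1)=e^{-i\beta|y|^2/2}\psi_0$. With the notation $\Jcal(\Phi):=\Ima(\Phi^*\beta\nabla\Phi)$, we have
\begin{equation}\label{eq:cont}
\del_s|\Phi^\infty|^2=-s^{-2}\dive\Jcal(\Phi^\infty).
\end{equation}

\begin{proposition}\label{prop:SP}
If $\psi_0$ is dispersive, then every Schwartz seminorm of $\Phi^\infty(s)$ is $O(\ell^m)$. Consequently $|\Phi^\infty|^2$ and $s\,\del_s|\Phi^\infty|^2$ are bounded in $\Scal$ for $s\ge1$.
\end{proposition}

\begin{proof}
We omit the superscript.

{\bf Step 1.} By \eqref{eq:H}, $\|\Phi\|_{L^\infty}\lesssim s^{1/6}$, and $\|\Phi\|$ is constant. Therefore
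\[
\|\nabla V\|_{L^\infty}\lesssim\|\Phi\|^{2/3}\|\Phi\|_{L^\infty}^{4/3}\lesssim s^{2/9},\qquad
\|\nabla^2V\|\lesssim\||\Phi|^2\|\lesssim s^{1/6}.
\]
Commuting \eqref{eq:lens} with one derivative gives $\|\nabla\Phi\|\lesssim s^{2/9}$. Commuting with two gives $\frac d{ds}\|\nabla^2\Phi\|\lesssim s^{-1}(s^{4/9}+s^{1/3})$. Thus $\|\Phi\|_{H^2}\lesssim s^{4/9}$.

{\bf Step 2.} Let $X_l=\|\Phi\|_{H^l}$ and $k\ge3$. By \eqref{eq:comm}, \eqref{eq:cont} and \eqref{eq:prod},
\begin{equation}\label{eq:SPineq}
\frac d{ds}X_l\lesssim s^{-1}\|\nabla V\|_{H^{k-1}}X_{l-1}\quad(1\le l\le k),\qquad
\frac d{ds}\|\nabla V\|_{H^{k-1}}\lesssim s^{-2}X_{k-1}X_k .
\end{equation}
Apply Lemma~\ref{lem:gron} with $\delta=4/9$ and $F=1+\sup_{[1,s]}\|\nabla V\|_{H^{k-1}}$, successively for $k=3,4,\dots$. We obtain $X_k\lesssim\ell^{2k}$ and $\|\nabla V\|_{H^k}\lesssim1$ for all $k$.

{\bf Step 3.} Let $X_{a,l}=\|\la y\ra^a\nabla^l\Phi\|$. All derivatives of $\nabla V$ are bounded, so for $a\ge1$
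\[
\frac d{ds}X_{a,l}\lesssim s^{-2}\big(X_{a-1,l+1}+X_{a-1,l}\big)+s^{-1}\sum_{l'<l}X_{a,l'} .
\]
Induction on $a$, and for fixed $a$ on $l$, gives $X_{a,l}\lesssim\ell^m$. The last assertion follows from \eqref{eq:cont}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}, assuming Theorem~\ref{thm:main}]
Put $s=1+\lambda t$ and $u=\mu s^{-3/2}e^{i\lambda\beta|x|^2/(2s)}\Phi(s,x/s)$. Then $\Phi(1)=\varphi$, and $\Phi$ solves \eqref{eq:lens} with the kinetic term multiplied by $\lambda^{-1}\le1$ and the potential term multiplied by $\mu^2/\lambda\le\kappa$. Hence \eqref{eq:SPineq} holds with an extra factor $\kappa$ in the first inequality.

As long as $\kappa\|\nabla V\|_{H^2}\le1$, these inequalities with $k=3$ give $X_l\lesssim\ell^l$ for $l\le3$, and then $\|\nabla V\|_{H^2}\le C$ with $C$ depending only on $\varphi$. For $\kappa=1/(2C)$ the bound therefore persists. Steps 2 and 3 above show that the local Schwartz solution is global. Finally $\|u\|_{L^\infty}\lesssim s^{-3/2}\ell^2$, so $\psi_0$ is dispersive.
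\end{proof}

\subsection{Transfer of the profile to hyperbolic space}

We now regard $\Phi^\infty(s,y)$ as a spinor on $\Sigma_\eps$.

\begin{lemma}\label{lem:transfer}
Let $\psi_0$ be dispersive and $W:=\Gcal|\Phi^\infty|^2$. Uniformly in $\eps\in(0,1]$, we have $\|\Phi^\infty\|_{H^k}\lesssim\ell^m$ and $\||\Phi^\infty|^2\|_{H^k}\lesssim1$. Moreover,
\begin{equation}\label{eq:limiteq}
i\del_s\Phi^\infty=\frac\beta{2s^2}\nabla^*\nabla\Phi^\infty+\frac{V^\infty}s\Phi^\infty+R^\infty,\qquad
\|R^\infty\|\lesssim\eps^2s^{-2}\ell^m,
\end{equation}
and
\begin{equation}\label{eq:WV}
|W-V^\infty|\lesssim\eps\la y\ra .
\end{equation}
\end{lemma}

\begin{proof}
The coefficients of $e_j-\del_{y^j}$, the matrices $\omega_j$, and the Levi-Civita coefficients of the frame $e_j$ are $\eps^2$ times functions whose derivatives all grow at most polynomially, uniformly in $\eps$. The volume element is at most $dy$. Thus all claims except \eqref{eq:WV} follow from Proposition~\ref{prop:SP}.

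The kernel of $\Gcal$ is $G=\frac\eps{4\pi}(\coth(\eps d)-1)$, where $d=d(y,y')$ is the geodesic distance. It satisfies $0\le(4\pi d)^{-1}-G\le\eps/(4\pi)$. Let $r=\max(|y|,|y'|)$. Since $\la\eps y\ra^{-2}|dy|^2\le h\le|dy|^2$ and balls about the origin are geodesically convex, we have $\la\eps r\ra^{-1}|y-y'|\le d\le|y-y'|$. It follows that
\[
\Big|\frac G{\la\eps y'\ra}-\frac1{4\pi|y-y'|}\Big|\lesssim\eps+\frac{\eps(|y|+|y'|)}{|y-y'|}.
\]
Integrating against $|\Phi^\infty(s,y')|^2dy'$, which is bounded in $\Scal$, gives \eqref{eq:WV}.
\end{proof}

\section{The Maxwell--Dirac model on hyperboloids}\label{sec:gauge}

\subsection{Gauge choice and local existence}

Let $E,B$ be $s^2$ times the electric and magnetic fields measured in the boosted frame. By conformal invariance, Maxwell's equations read
\begin{equation}\label{eq:maxwell}
\eps s\,\del_sE=\curl B-\Psi^*\alpha\Psi,\qquad \eps s\,\del_sB=-\curl E,\qquad\dive E=|\Psi|^2,
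\end{equation}
with $E=-\nabla V-\eps s\,\del_sA$ and $B=\curl A$. A gauge transformation adds $dg$ to the potential one-form and multiplies the spinor by $e^{i\eps g}$. We impose the Coulomb gauge on each hyperboloid:
\begin{equation}\label{eq:coulomb}
\dive A=0,\qquad V=\Gcal|\Psi|^2,\qquad\text{so that}\qquad\nabla V=(\PP-1)E,\quad\eps s\,\del_sA=-\PP E .
\end{equation}

\begin{lemma}\label{lem:local}
Fix $c$. Data $(\Psi,A,E)(1)\in H^\infty$ with $\dive A=0$ and $\dive E=|\Psi|^2$ generate a local $H^\infty$ solution of \eqref{eq:dirac}, \eqref{eq:maxwell}, \eqref{eq:coulomb}. It extends as long as $\|(\Psi,E,B)\|_{H^2}$ stays bounded.
\end{lemma}

\begin{proof}
In the gauge $V=0$ we have $\eps s\,\del_sA=-E$, and $(\Psi,A,E,B)$ solves a semilinear symmetric hyperbolic system with quadratic nonlinearities. Duhamel's formula gives a local $H^\infty$ solution, which extends while its $H^2$ norm is bounded. The constraints $B=\curl A$ and $\dive E=|\Psi|^2$ propagate.

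For fixed $\eps>0$ the spectral gap of $\Sigma_\eps$ makes $\Gcal$ bounded from $H^k$ to $H^{k+2}$. The gauge function $g=-c\int_1^s\Gcal|\Psi|^2\,d\sigma/\sigma$ leads to \eqref{eq:coulomb}. On a bounded interval, an $H^2$ bound on $(\Psi,E,B)$ in the new gauge controls $g$, and hence all unknowns of the old gauge, in $H^2$.
\end{proof}

\subsection{From the initial plane to the first hyperboloid}

\begin{proposition}\label{prop:data}
For admissible data and large $c$, the system \eqref{eq:MD} has a smooth solution in a neighborhood of the region between $\{t=0\}$ and $\Hcal_1$. On this region $\psi,\bE,\bB$ are bounded uniformly in $c$. After a gauge transformation, the data induced on $\Hcal_1$ satisfy $\dive A=0$ and, for every $k$,
\begin{equation}\label{eq:H1data}
\|(\Psi,A,E,B)(1)\|_{H^k}\lesssim1,\qquad\|\Psi(1)-\Phi^\infty(1)\|\lesssim\eps .
\end{equation}
\end{proposition}

\begin{proof}
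{\bf Step 1.} Let $V_Q$ be smooth, radial and equal to $Q/(4\pi|x|)$ for $|x|\ge R$. We take the gauge $\bV=V_Q$ and use the time $x^0=ct$. With $\bE'=\bE+\nabla V_Q$, and with Euclidean derivatives, the equations become
\[
\begin{aligned}
&\del_0\psi+\alpha\cdot\nabla\psi+ic\beta\psi=i\eps(\alpha\cdot\bA-V_Q)\psi,\\
&\del_0\bA=-\bE',\qquad\del_0\bE'=\curl\bB-\psi^*\alpha\psi,\qquad\del_0\bB=-\curl\bE'.
\end{aligned}
\]
The only large coefficient, $ic\beta$, is constant and skew-Hermitian, so it drops out of all energy estimates. Hence $w=(\psi,\bA,\bE',\bB)$ exists for $|x^0|\le b$, with $b>0$ and all $H^k(\RR^3)$ bounds independent of $c$. By the equations, every $(\eps\del_0)^n\del_x^aw$ is uniformly bounded as well. Moreover $w=0$ for $|x|\ge R+|x^0|$, and we extend $w$ by zero to all of this exterior region.

{\bf Step 2.} The hyperboloid $\Hcal_1$ is the graph $x^0=\zeta(x):=c(\la\eps x\ra-1)$, on which $y=x$. On the ball $D=\{|x|\le R+1\}$ we have $c\zeta=|x|^2/2+O(\eps^2)$ in every $C^k$ norm. For large $c$ it follows that $\zeta<\min(b,1)$ on $D$. Since $|x|-\zeta(x)$ increases with $|x|$, we also have $|x|>R+\zeta(x)$ outside $D$. The solution is thus defined near $\{0\le x^0\le\zeta\}$.

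Each tangential derivative produces $\del_0$ only with a factor $O(\eps)$. Hence $w|_{\Hcal_1}$ is supported in $D$ and bounded in every $C^k$. As $\del_0(e^{icx^0\beta}\psi)=O(1)$, we obtain
\[
\psi|_{\Hcal_1}=e^{-i\beta|x|^2/2}\psi_0+O(\eps).
\]
On $D$ we have $\Lambda=I_4+O(\eps)$ in every $C^k$. Outside $D$, the spinor and $B$ vanish, and $E$ is $Q/(4\pi|y|^2)$ times the unit radial vector, because a radial boost preserves a radial electric field. This field is bounded in $H^k(\Sigma_\eps\setminus D)$ uniformly in $\eps$.

{\bf Step 3.} The potential induced on $\Hcal_1$ is $A'-V_Q\,d\zeta$, where $A'=\bA|_{\Hcal_1}\cdot dy$. Since $V_Q$ and $\zeta$ are radial, $V_Q\,d\zeta=dg_1$ with $g_1(0)=0$. The gauge function $g=g_1+\Gcal\dive A'$ gives $A(1)=\PP A'$, which is bounded in $H^k$. By \eqref{eq:green} and \eqref{eq:sob}, $g$ is bounded in every $C^k(D)$. Thus $e^{i\eps g}=1+O(\eps)$ on the support of the spinor, and \eqref{eq:H1data} follows.
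\end{proof}

Any solution from Lemma~\ref{lem:local} with these data patches with the solution just constructed. Indeed, near $\Hcal_1$ both can be put in the gauge $V=0$ with the same Cauchy data, and there they agree by local uniqueness for symmetric hyperbolic systems. The same local uniqueness gives uniqueness up to gauge for \eqref{eq:MD}. It remains to study the region $s\ge1$.

\section{Structure of the nonlinearities}\label{sec:structure}

\subsection{A corrected electric field}

Define the real vector fields
\[
P^j:=\Psi^*i\beta\alpha^j\Psi,\qquad
J^j:=\Rea\big(\Psi^*\beta\alpha^j\,\alpha\cdot\pi\Psi\big),\qquad
\tE:=E-\frac\eps{2s}P .
\]

\begin{lemma}[Removal of the singular current]\label{lem:gordon}
One has
\begin{equation}\label{eq:newmax}
\del_s\tE=\frac cs\curl B-\frac1{s^2}\Big(J-\frac\eps2P\Big),\qquad
\del_sB=-\frac cs\curl\tE-\frac1{2s^2}\curl P .
\end{equation}
\end{lemma}

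\begin{proof}
The matrix $i\beta\alpha^j$ is Hermitian, so $\del_sP^j=2\Rea(\Psi^*\beta\alpha^j\,i\del_s\Psi)$. Insert \eqref{eq:dirac}. The term with $V$ vanishes because $\Psi^*\beta\alpha^j\Psi$ is imaginary, and $\beta\alpha^j\beta=-\alpha^j$. We arrive at Gordon's identity
\[
\Psi^*\alpha\Psi=\frac\eps sJ-\frac{\eps^2}2\del_sP .
\]
Substitution in \eqref{eq:maxwell} gives \eqref{eq:newmax}.
\end{proof}

The sources in \eqref{eq:newmax} are bounded in $c$ and carry the factor $s^{-2}$. They contain one derivative of $\Psi$. This is affordable, since Proposition~\ref{prop:dirac} requires one derivative fewer of the fields than of the spinor.

\subsection{A corrected spinor}

The first step of the Foldy--Wouthuysen transformation \cite{FW} is
\[
\Tcal:=\frac\eps{2s}\beta\,\alpha\cdot\pi,\qquad\Phi^c:=e^{ic^2(s-1)\beta}(\Psi+\Tcal\Psi),\qquad V^c:=\Gcal|\Phi^c|^2 .
\]

\begin{lemma}[Reduction to a Schr\"odinger equation]\label{lem:FW}
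Suppose that $\|\Psi\|_{H^4}+\|E\|_{H^3}+\|\nabla A\|_{H^3}\lesssim\ell^m$ on $[1,s_*]$. Then, on this interval,
\begin{equation}\label{eq:Tbound}
\|\Tcal\Psi\|_{H^3}\lesssim\eps s^{-1}\ell^m,\qquad\|\Phi^c\|_{H^3}\lesssim\ell^m,
\end{equation}
and
\begin{equation}\label{eq:ceq}
i\del_s\Phi^c=\frac\beta{2s^2}\nabla^*\nabla\Phi^c+\frac{V^c}s\Phi^c+R^c,\qquad\|R^c\|\lesssim\eps s^{-2}\ell^m .
\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{eq:Tbound} follow from \eqref{eq:prodA}. Since $\alpha\cdot\pi$ anticommutes with $\beta$,
\[
(1+\Tcal)\Big(c^2\beta+\frac cs\alpha\cdot\pi\Big)=c^2\beta(1+\Tcal)+\frac\beta{2s^2}(\alpha\cdot\pi)^2 .
\]
Hence the equation in \eqref{eq:ceq} holds with
\[
\begin{aligned}
e^{-ic^2(s-1)\beta}R^c={}&\frac\beta{2s^2}\Big(\big((\alpha\cdot\pi)^2-\nabla^*\nabla\big)\Psi-\nabla^*\nabla\Tcal\Psi\Big)\\
&+\frac1s[\Tcal,V]\Psi+i(\del_s\Tcal)\Psi+\frac{V-V^c}s(1+\Tcal)\Psi .
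\end{aligned}
\]
The Lichnerowicz formula $(-i\alpha\cdot\nabla)^2=\nabla^*\nabla-\frac32\eps^2$ shows that
\[
\big|\big((\alpha\cdot\pi)^2-\nabla^*\nabla\big)\Psi\big|\lesssim\eps\big(|A||\nabla\Psi|+(1+|\nabla A|+|A|^2)|\Psi|\big).
\]
By \eqref{eq:coulomb},
\[
[\Tcal,V]=-\frac{i\eps}{2s}\beta\,\alpha\cdot(\PP-1)E,\qquad
\del_s\Tcal=-\frac1s\Tcal+\frac\eps{2s^2}\beta\,\alpha\cdot\PP E .
\]
Finally, \eqref{eq:green} and \eqref{eq:Tbound} give $\|V-V^c\|_{L^6}\lesssim\||\Psi|^2-|\Phi^c|^2\|_{L^{6/5}}\lesssim\eps s^{-1}\ell^m$. Each term of $R^c$ is therefore $O(\eps s^{-2}\ell^m)$ in $L^2$.
\end{proof}

\section{Bootstrap argument}\label{sec:boot}

\subsection{Statement on hyperboloids}

We prove the following more precise result, in the gauge fixed in Section~\ref{sec:gauge}.

\begin{theorem}\label{thm:full}
Under the assumptions of Theorem~\ref{thm:main} and for $c\ge c_0$, the solution exists for all $s\ge1$. For every $k$,
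\begin{equation}\label{eq:bounds}
\|(E,B)\|_{H^k}+\big\||\Psi|^2\big\|_{H^k}\lesssim1,\qquad\|\Psi\|_{H^k}\lesssim\ell^{2k},
\end{equation}
and
\begin{equation}\label{eq:conv}
\big\|\Psi(s)-e^{-ic^2(s-1)\beta}\Phi^\infty(s)\big\|\lesssim\eps\,\ell^m .
\end{equation}
There are scattering states $\Phi^c_+\in L^2(\Sigma_\eps)$ and $\Phi^\infty_+\in L^2(\RR^3)$ such that
\begin{equation}\label{eq:scat}
\big\|e^{ic^2(s-1)\beta}\Psi(s)-e^{-iV^c_+\log s}\Phi^c_+\big\|
+\big\|\Phi^\infty(s)-e^{-iV^\infty_+\log s}\Phi^\infty_+\big\|_{L^2(\RR^3)}\lesssim s^{-1}\ell^m,
\end{equation}
where $V^c_+=\Gcal|\Phi^c_+|^2$ and $V_+^\infty=(4\pi|y|)^{-1}*|\Phi^\infty_+|^2$. Furthermore,
\begin{equation}\label{eq:unif}
\|\Phi^c_+-\Phi^\infty_+\|+\sup_{s\ge1}\big\||\Psi(s)|^2-|\Phi^\infty(s)|^2\big\|\lesssim\eps(\log c)^m .
\end{equation}
\end{theorem}

\subsection{Bootstrap assumption and energy estimates}

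Fix $\delta=4/9$. By Lemma~\ref{lem:transfer} there is $K$, independent of $\eps$, with $\|\Phi^\infty(s)\|_{H^2}\le Ks^\delta$ for all $s\ge1$. We assume that the solution exists on $[1,s_*]$ and satisfies there
\begin{equation}\label{eq:boot}
\|\Psi(s)\|_{H^2}\le(K+2)s^\delta .
\end{equation}
By \eqref{eq:H1data} and interpolation, this holds for some $s_*>1$ when $c$ is large. Constants below may depend on $K$.

\begin{proposition}\label{prop:apriori}
Under \eqref{eq:boot}, the bounds \eqref{eq:bounds} and $\|\nabla A\|_{H^k}\lesssim\ell$ hold on $[1,s_*]$ for every $k$.
\end{proposition}

\begin{proof}
Let $X_l=\|\Psi\|_{H^l}$. We argue by induction on $k\ge3$, assuming $X_{k-1}\lesssim s^\delta$; for $k=3$ this is \eqref{eq:boot}. Put
\[
F(s):=1+\sup_{[1,s]}\|(\tE,B)\|_{H^{k-1}} .
\]

{\bf Step 1. The potentials.} Since $\|P\|_{H^{k-1}}\lesssim s^{2\delta}\le s$, we have $\|E\|_{H^{k-1}}\lesssim F$. By \eqref{eq:coulomb} and \eqref{eq:H1data},
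\[
\|\nabla V\|_{H^{k-1}}\lesssim F,\qquad
\eps\|A(s)\|\le\eps\|A(1)\|+\int_1^s\|E\|\frac{d\sigma}\sigma\lesssim\ell F .
\]
The factor $\eps$ on the left is exactly the one in \eqref{eq:divcurl}. Hence $\|\nabla A\|_{H^{k-1}}\lesssim\ell F$.

{\bf Step 2. The energies.} Proposition~\ref{prop:dirac} now gives the first inequality in Lemma~\ref{lem:gron}. By \eqref{eq:prod} and \eqref{eq:prodA},
\[
\|J\|_{H^{k-1}}+\|P\|_{H^k}\lesssim X_{k-1}X_k+\ell FX_{k-1}^2 .
\]
So \eqref{eq:maxen}, applied to \eqref{eq:newmax}, gives the second inequality. We conclude that $F\lesssim1$ and $X_l\lesssim\ell^{2l}$ for $l\le k$. In particular $X_k\lesssim s^\delta$, which continues the induction. The bound on $|\Psi|^2=\dive E$ follows from the bound on $E$.
\end{proof}

\subsection{Comparison with the limit profile}

Proposition~\ref{prop:apriori} allows us to use Lemma~\ref{lem:FW}. Set
\[
Z:=\Phi^c-\Phi^\infty,\qquad U:=V^c-W=\Gcal\big(|\Phi^c|^2-|\Phi^\infty|^2\big).
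\]

\begin{proposition}\label{prop:diff}
Under \eqref{eq:boot}, we have $\|U\|_{L^2+L^6}\lesssim\eps$ and $\|Z\|\lesssim\eps\ell^m$ on $[1,s_*]$.
\end{proposition}

\begin{proof}
Let $M(s):=\eps+\sup_{[1,s]}\|U\|_{L^2+L^6}$. By \eqref{eq:H1data}, \eqref{eq:Tbound} and \eqref{eq:green}, we have $\|Z(1)\|+M(1)\lesssim\eps$.

{\bf Step 1. The spinor.} Subtracting \eqref{eq:limiteq} from \eqref{eq:ceq} gives
\[
i\del_sZ=\frac\beta{2s^2}\nabla^*\nabla Z+\frac{V^c}sZ+\frac{U+W-V^\infty}s\Phi^\infty+R^c-R^\infty .
\]
The first two terms define a symmetric operator. Also $\|U\Phi^\infty\|\lesssim\|U\|_{L^2+L^6}\|\Phi^\infty\|_{H^2}$, while $\|(W-V^\infty)\Phi^\infty\|\lesssim\eps\ell^m$ by \eqref{eq:WV} and Proposition~\ref{prop:SP}. Integration in time yields
\begin{equation}\label{eq:Z}
\|Z(s)\|\lesssim\ell^mM(s).
\end{equation}

{\bf Step 2. The potential.} We estimate $U$ through its time derivative, from which the real potentials drop out. For $a\in\{c,\infty\}$, the equations \eqref{eq:ceq} and \eqref{eq:limiteq} give, on $\Sigma_\eps$,
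\begin{equation}\label{eq:dens}
\del_s|\Phi^a|^2=-s^{-2}\dive\Jcal(\Phi^a)+2\Ima\big((\Phi^a)^*R^a\big).
\end{equation}
To avoid differentiating $Z$, write
\[
\Jcal(\Phi^c)-\Jcal(\Phi^\infty)=Y+\nabla\Ima\big((\Phi^\infty)^*\beta Z\big),\qquad
Y:=\Ima\big(Z^*\beta\nabla\Phi^c-(\nabla\Phi^\infty)^*\beta Z\big).
\]
Since $\Gcal\dive\nabla=-1$, we find
\[
\del_sU=-s^{-2}\Gcal\dive Y+s^{-2}\Ima\big((\Phi^\infty)^*\beta Z\big)
+2\,\Gcal\Ima\big((\Phi^c)^*R^c-(\Phi^\infty)^*R^\infty\big).
\]
Both profiles are $O(\ell^m)$ in $H^3$, so $\|Y\|\lesssim\ell^m\|Z\|$. We bound the middle term in $L^2$, and the other two in $L^6$ by \eqref{eq:green}. This gives
\[
\|\del_sU\|_{L^2+L^6}\lesssim s^{-2}\ell^m(\|Z\|+\eps).
\]
Together with \eqref{eq:Z}, we obtain $M(s)\lesssim\eps+\int_1^s\sigma^{-2}\ell^mM\,d\sigma$. Gronwall's inequality gives $M\lesssim\eps$, and \eqref{eq:Z} completes the proof.
\end{proof}

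\subsection{Closing the argument}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
{\bf Step 1. Global existence.} Proposition~\ref{prop:diff} and \eqref{eq:Tbound} give \eqref{eq:conv} on $[1,s_*]$. Interpolating with the $H^4$ bounds on $\Psi$ and $\Phi^\infty$, we get
\[
\big\|\Psi-e^{-ic^2(s-1)\beta}\Phi^\infty\big\|_{H^2}\le C\eps^{1/2}\ell^m\le C'\eps^{1/2}s^\delta,
\]
with $C'$ independent of $c$ and $s_*$. If $c_0\ge C'^2$, then \eqref{eq:boot} holds with $K+1$ in place of $K+2$. By continuity, Proposition~\ref{prop:apriori} and Lemma~\ref{lem:local}, the solution is global. Thus \eqref{eq:bounds} and \eqref{eq:conv} hold for all $s\ge1$.

{\bf Step 2. Modified scattering.} By \eqref{eq:dens}, $\del_s|\Phi^c|^2=O(s^{-2}\ell^m)$ in $L^{6/5}\cap L^2$. Hence $|\Phi^c|^2$ has a limit $\rho_+^c$, and with $V_+^c:=\Gcal\rho^c_+$,
\begin{equation}\label{eq:tail}
\big\||\Phi^c(s)|^2-\rho^c_+\big\|+\|V^c(s)-V^c_+\|_{L^6}\lesssim s^{-1}\ell^m .
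\end{equation}
It follows from \eqref{eq:ceq} that
\[
i\del_s\big(e^{iV_+^c\log s}\Phi^c\big)=e^{iV^c_+\log s}\Big(\frac\beta{2s^2}\nabla^*\nabla\Phi^c+\frac{V^c-V^c_+}s\Phi^c+R^c\Big)
\]
is $O(s^{-2}\ell^m)$ in $L^2$. So $e^{iV_+^c\log s}\Phi^c$ converges in $L^2$, at the rate $s^{-1}\ell^m$, to a limit $\Phi^c_+$ with $|\Phi_+^c|^2=\rho_+^c$. The same argument applies to \eqref{eq:lens} in Euclidean norms. In view of \eqref{eq:Tbound}, this proves \eqref{eq:scat}.

{\bf Step 3. Uniformity in time.} We match the two kinds of estimates at a time depending on the small parameter, as in \cite{Smi} for a semiclassical limit. Here that time is $s=c$. Write $\theta=\eps(\log c)^m$.

For $s\le c$, the estimate \eqref{eq:conv} and the $L^\infty$ bounds give $\||\Psi|^2-|\Phi^\infty|^2\|\lesssim\theta$. For $s\ge c$, each of the two densities stays within $O(\theta)$ of its value at $s=c$, by \eqref{eq:Tbound}, \eqref{eq:tail} and the Euclidean analogue of \eqref{eq:tail}.

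Next, \eqref{eq:scat} and \eqref{eq:conv} at $s=c$ give
\[
\|\Phi_+^c-\Phi_+^\infty\|\lesssim\theta+(\log c)\,\big\|(V^c_+-V^\infty_+)\Phi^\infty(c)\big\| .
\]
At $s=c$ we decompose $V^c_+-V^\infty_+=(V^c_+-V^c)+U+(W-V^\infty)+(V^\infty-V_+^\infty)$. By \eqref{eq:tail} and its analogue, Proposition~\ref{prop:diff} and \eqref{eq:WV}, each term contributes $O(\theta)$. This proves \eqref{eq:unif}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Global existence follows from Theorem~\ref{thm:full}, Proposition~\ref{prop:data} and the patching in Section~\ref{sec:gauge}. Put $\tau=1+t$. Where $|x|\le c\tau/2$, we have $s\simeq\tau$ and the boost is bounded. So \eqref{eq:decay} follows from \eqref{eq:bounds} where $s\ge1$, and from Proposition~\ref{prop:data} where $s<1$.

It remains to prove \eqref{eq:flat}. We may take $\eta<1/4$ and $c$ large depending on $\eta$, since the left-hand side is at most $2Q$. By \eqref{eq:bounds} and Lemma~\ref{lem:transfer}, both densities in \eqref{eq:unif} are bounded in every $H^k$. Interpolation gives
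\begin{equation}\label{eq:Linf}
\sup_{s\ge1}\big\||\Psi|^2-|\Phi^\infty|^2\big\|_{L^\infty}\lesssim c^{\eta-1}.
\end{equation}

Let $\nu=c^{2\eta-2}$. For $t\le\nu$ we have $ct\le b$, so Step 1 of Proposition~\ref{prop:data} applies. Since $\del_0|\psi|^2=-\dive(\psi^*\alpha\psi)$, the density $|\psi(t)|^2$ differs from $|\psi_0|^2$ by $O(c\nu)$ in $L^1$. The density $|u(t)|^2$ differs from it by $O(\nu)$.

For $t\ge\nu$, consider $\Omega=\{|x|\le c^\eta\tau\}$. On $\Omega$ we have $s^2\ge(1+\nu)^2(1-\nu)\ge1$, $s/\tau=1+O(\nu)$, and $\Lambda=I_4+O(c^{\eta-1})$. Using in turn \eqref{eq:bounds}, \eqref{eq:Linf} and Proposition~\ref{prop:SP}, we find on $\Omega$
\[
\begin{aligned}
\tau^3|\psi(t,x)|^2&=|\Psi(s,y)|^2+O(c^{\eta-1})=|\Phi^\infty(s,y)|^2+O(c^{\eta-1})\\
&=|\Phi^\infty(\tau,x/\tau)|^2+O(c^{\eta-1})=\tau^3|u(t,x)|^2+O(c^{\eta-1}).
\end{aligned}
\]
Hence $\||\psi|^2-|u|^2\|_{L^1(\Omega)}\lesssim c^{4\eta-1}$. Since $|\Phi^\infty|^2$ is bounded in $\Scal$, the charge of $u(t)$ outside $\Omega$ is $O(c^{-1})$. The spinor $\psi(t)$ has compact support by finite speed of propagation, and both $\psi(t)$ and $u(t)$ have total charge $Q$. So the charge of $\psi(t)$ outside $\Omega$ is $O(c^{4\eta-1})$. Replacing $\eta$ by $\eta/4$ gives \eqref{eq:flat}.
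\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} \textsc{L. Andersson and V. Moncrief}, Einstein spaces as attractors for the Einstein flow, J. Differential Geom. 89 (2011), 1--47.

\bibitem{BF} \textsc{H. Barzegar and D. Fajman}, Stable cosmologies with collisionless charged matter, arXiv:2012.14241.

\bibitem{BMS} \textsc{P. Bechouche, N.J. Mauser, and S. Selberg}, On the asymptotic analysis of the Dirac--Maxwell system in the nonrelativistic limit, J. Hyperbolic Differ. Equ. 2 (2005), 129--182.

\bibitem{CH} \textsc{T. Candy and S. Herr}, The massless and the non-relativistic limit for the cubic Dirac equation, arXiv:2308.12057.

\bibitem{CL} \textsc{Y. Cho and K. Lee}, The global dynamics for the Maxwell--Dirac system, arXiv:2406.18887.

\bibitem{CL2} \textsc{Y. Cho and K. Lee}, The retarded interaction and non-scattering for 3D Maxwell--Dirac system, arXiv:2611.17595.

\bibitem{CS} \textsc{A. Comech and D. Stuart}, Small amplitude solitary waves in the Dirac--Maxwell system, Commun. Pure Appl. Anal. 17 (2018), 1349--1370.

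\bibitem{DLW} \textsc{S. Dong, P.G. LeFloch, and Z. Wyatt}, Global evolution of the U(1) Higgs boson: nonlinear stability and uniform energy bounds, Ann. Henri Poincar\'e 22 (2021), 677--713; arXiv:1902.02685.

\bibitem{FST} \textsc{M. Flato, J.C.H. Simon, and E. Taflin}, Asymptotic completeness, global existence and the infrared problem for the Maxwell--Dirac equations, Mem. Amer. Math. Soc. 127 (1997).

\bibitem{FW} \textsc{L.L. Foldy and S.A. Wouthuysen}, On the Dirac theory of spin 1/2 particles and its non-relativistic limit, Phys. Rev. 78 (1950), 29--36.

\bibitem{Geo} \textsc{V. Georgiev}, Small amplitude solutions of the Maxwell--Dirac equations, Indiana Univ. Math. J. 40 (1991), 845--883.

\bibitem{Gor} \textsc{W. Gordon}, Der Strom der Diracschen Elektronentheorie, Z. Phys. 50 (1928), 630--632.

\bibitem{HN} \textsc{N. Hayashi and P.I. Naumkin}, Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations, Amer. J. Math. 120 (1998), 369--389.

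\bibitem{Heb} \textsc{E. Hebey}, \textsl{Nonlinear analysis on manifolds: Sobolev spaces and inequalities}, Courant Lecture Notes 5, 1999.

\bibitem{HIS} \textsc{S. Herr, M. Ifrim, and M. Spitz}, Modified scattering for the three dimensional Maxwell--Dirac system, Ann. PDE 12 (2026), article 14.

\bibitem{KP} \textsc{J. Kato and F. Pusateri}, A new proof of long-range scattering for critical nonlinear Schr\"odinger equations, Differential Integral Equations 24 (2011), 923--940.

\bibitem{Kla} \textsc{S. Klainerman}, Global existence of small amplitude solutions to nonlinear Klein--Gordon equations in four space-time dimensions, Comm. Pure Appl. Math. 38 (1985), 631--641.

\bibitem{LM} \textsc{P.G. LeFloch and Y. Ma}, \textsl{The hyperboloidal foliation method}, World Scientific, 2014.

\bibitem{MN} \textsc{N. Masmoudi and K. Nakanishi}, Nonrelativistic limit from Maxwell--Klein--Gordon and Maxwell--Dirac to Poisson--Schr\"odinger, Int. Math. Res. Not. 2003, no. 13, 697--734.

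\bibitem{Nak} \textsc{K. Nakanishi}, Nonrelativistic limit of scattering theory for nonlinear Klein--Gordon equations, J. Differential Equations 180 (2002), 453--470.

\bibitem{Smi} \textsc{M. Smith}, The semiclassical limit from Hartree to Vlasov at positive density: strong uniform-in-time convergence and scattering, arXiv:2607.22490.

\bibitem{Tsu} \textsc{Y. Tsutsumi}, Global solutions for the Dirac--Proca equations with small initial data in $3+1$ space time dimensions, J. Math. Anal. Appl. 278 (2003), 485--499.

\end{thebibliography}
\end{document}
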